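\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.12in]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sn}{\mathfrak S}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inj}[1]{\lVert #1\rVert_\vee}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\proj}{\mathsf P}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\sgn}{\operatorname{sgn}}
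\newcommand{\diag}{\operatorname{diag}}

\title[Product states and Caputo's conjecture]
{Product states and Caputo's conjecture\\for uniform hypergraphs of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60J27; Secondary 20C30, 05C65, 60K35, 15A69}
\keywords{Caputo's conjecture, spectral gap, block shuffle, uniform hypergraph,
highest weight vector, injective norm}

\begin{document}

\begin{abstract}
Caputo's conjecture, the hypergraph form of Aldous's spectral gap conjecture,
predicts that the block shuffle on a weighted hypergraph has the same spectral
gap as the walk of a single particle.  We prove it for all $r$-uniform
hypergraphs once $r$ exceeds an absolute constant, with no condition on the
weights or on the number of vertices.  For an arbitrary hypergraph whose edges
all exceed this size, we show that the gap of the shuffle is exactly the gap
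of two indistinguishable particles.  We also prove the two-particle case of
the conjecture for uniform hypergraphs of every rank.  In place of the Octopus
inequality, we use a maximum principle: an eigenvector is evaluated at its
nearest product state, and this state supplies a test function for one
particle.
\end{abstract}

\maketitle

\section{Introduction}

The Octopus inequality settles the spectral gap problem for shuffles which
exchange two cards at a time; we study the problem for shuffles which mix many
cards at once.

Give each subset $A$ of $[n]=\set{1,\ldots,n}$ a weight $w_A\geqslant0$, and
call $A$ an \textbf{edge} if $w_A>0$ and $\abs A\geqslant2$.  In the
\textbf{block shuffle}, one labelled particle sits at each vertex, and the
particles in $A$ are permuted uniformly at rate $w_A$.  When all edges have two
vertices, Caputo, Liggett, and Richthammer~\cite{CLR} proved Aldous's
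conjecture that this process has the same spectral gap as the walk of one
particle.  Their proof eliminates one vertex at a time by means of the Octopus
inequality, which Zhu~\cite{Zhu} has recently derived from positivity of the
universal Pl\"ucker coordinates.

\textbf{Caputo's conjecture} asserts that the two gaps agree for every weighted
hypergraph; see \cite[p.~301]{Cesi}, \cite[p.~78]{Legacy}, and
\cite[Conjecture~1.2]{AlonKozmaPuder}.  Bristiel and
Caputo~\cite[Theorem~1.8]{BristielCaputo} proved it when $w_A$ depends only on
$\abs A$.  Alon, Kozma, and Puder~\cite{AlonKozmaPuder} proved it when every
edge consists of a fixed set and at most two further vertices, for certain
trees of edges, and when every edge has at least $n-1$ vertices.  Their
generalised Octopus inequalities, two of which are reproved in~\cite{Zhu}, were
designed for this problem, and they also give examples which limit the method
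of vertex elimination.  The recent papers
\cite{CaputoQuattropaniSau,LevhariPuder} record the conjecture as open.

Reductions to two particles are known for related questions.  Caputo,
Quattropani, and Sau~\cite{CaputoQuattropaniSau} proved one for the spectral
gap of stochastic exchange models on hypergraphs, as conjectured by Alon and
Puder~\cite{AlonPuder}.  Connor and Pymar~\cite{ConnorPymar} bounded the mixing
time of the exclusion process on a class of regular hypergraphs in terms of
that of two particles.

Let $\Sn_A\leqslant\Sn_n$ be the group of permutations supported on $A$, and put
\[
 \proj_A=\frac1{\abs A!}\sum_{\sigma\in\Sn_A}\sigma,
 \qquad
 H=\sum_Aw_A(1-\proj_A)\in\C[\Sn_n].
\]
Sums over $A$ run over the edges, of which we assume there is at least one.
For $\lambda\vdash n$, let $\gamma_\lambda$ be the least eigenvalue of $H$ on
the Specht module $S^\lambda$.  The gaps of one particle and of the block
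shuffle are
\[
 \gamma=\gamma_{(n-1,1)},
 \qquad
 \gap(w)=\min_{\lambda\neq(n)}\gamma_\lambda.
\]
We say that the hypergraph is \textbf{overlap-uniform} if any two edges with
more than one common vertex have the same cardinality.  Uniform hypergraphs and
linear hypergraphs have this property.

\begin{theorem}\label{thm:uniform}
There is an absolute constant $r_0$ such that
\[
 \gap(w)=\gamma
\]
for every overlap-uniform weighted hypergraph whose edges have at least $r_0$
vertices.  In particular, if $r\geqslant r_0$, then Caputo's conjecture holds
for every $r$-uniform hypergraph, for all $n$ and all weights.
\end{theorem}

To our knowledge, the conjecture was previously known for all $r$-uniform
hypergraphs on arbitrarily many vertices only when $r=2$.  Our proof gives
$r_0=10^{34}$; we have not tried to optimise this value.  Without any
assumption on the overlaps, a single representation is left undecided.

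\begin{theorem}\label{thm:two-particle-reduction}
Let $r\geqslant r_0$, and suppose that every edge has at least $r$ vertices.
Then
\[
 \gap(w)=\min\bigl\{\gamma,\gamma_{(n-2,2)}\bigr\}
 \geqslant\frac{r-2}{r-1}\,\gamma.
\]
Thus the block shuffle has the same spectral gap as the exclusion process with
two indistinguishable particles.
\end{theorem}

Both results follow from estimates for individual representations, and these
apply to small edges as well.  The \textbf{depth} of $\lambda\vdash n$ is
$n-\lambda_1$.

\begin{theorem}\label{thm:ranges}
Let $\lambda\vdash n$ have depth $k$.  Then $\gamma_\lambda\geqslant\gamma$ in
each of the following cases:
\begin{enumerate}
\item[(i)] $k\geqslant3$, and every edge has at least $10^4k^6$ vertices;
\item[(ii)] $k\geqslant10^5$, and every edge has at least three vertices;
\item[(iii)] $k=2$, and the hypergraph is overlap-uniform.
\end{enumerate}
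\end{theorem}

For (i) and (ii), we regard an eigenvector as a multilinear form and evaluate
the eigenvalue equation at a point where the form attains its norm.  Such a
point defines a vector-valued function $y$ on $[n]$.  Each $\proj_A$ lowers the
value of the form, by an amount which we compare with the variance of $y$ on
$A$.  The comparison has room to spare unless nearly all the variance of $y$
lies inside $A$.  In that case there is a small error, which we absorb by
splitting $y$ into its positive and negative parts.  This last step is what
makes the results exact.  Part (iii) has a separate quadratic proof.

The idea of controlling high degrees by the variance of an averaged function
is close in spirit to the analysis of the averaging
process~\cite{AldousLanoue} and of the hidden model
in~\cite{CaputoQuattropaniSau}.  For graphs, Alon~\cite{Alon} has shown by a
different method that $\gamma_\lambda\geqslant ck\gamma$ for $k\leqslant n/2$,
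with a universal $c>0$.  We do not prove Caputo's conjecture in full; the
remaining cases are described in the final remark.

\section{Folding a test function}\label{sec:folding}

Let $y$ be a function from $[n]$ to a finite-dimensional Euclidean space, and
write $\norm y^2=\sum_i\norm{y(i)}^2$.  Complex vector spaces are regarded as
real ones when necessary.  On such functions, $\proj_A$ acts as the orthogonal
projection $\Pi_A$ which replaces the values on $A$ by their mean.  Put
$Q_A=1-\Pi_A$ and $Q=Q_{[n]}$.  These projections commute with $Q$, and
$Q_AQ=Q_A$.  Applying the definition of $\gamma$ to each coordinate gives
\begin{equation}\label{eq:poincare}
 \sum_Aw_A\norm{Q_Ay}^2\geqslant\gamma\norm{Qy}^2.
\end{equation}
We shall also use
\begin{equation}\label{eq:pairs}
 \norm{Q_Ay}^2=\frac1{\abs A}\sum_{\set{i,j}\subseteq A}\norm{y(i)-y(j)}^2.
\end{equation}
Write
\[
 \eta_A=\left(\frac1{\abs A}-\frac1n\right)^{1/2}.
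\]
Then $\norm{Q\ind_A}=\abs A\eta_A$, and consequently
\begin{equation}\label{eq:supported}
 \norm{\Pi_AQy}=\eta_A\Bigl\lVert\sum_iy(i)\Bigr\rVert
 \qquad\text{if $y$ is supported on $A$.}
\end{equation}

We call $y$ a \textbf{configuration} if it has mean zero and norm one.  In
this case we put $s_A=\norm{Q_Ay}^2$, so that $1-s_A=\norm{\Pi_Ay}^2$.
Inequality~\eqref{eq:poincare} says that $\gamma\leqslant\sum_Aw_As_A$.  The
following variant is weaker at edges with small $s_A$, but stronger at edges
with $s_A$ close to one.

\begin{proposition}\label{prop:folding}
Every configuration satisfies
\[
 \gamma\leqslant\sum_Aw_As_A
 \left(1+\frac{1-s_A}4-\frac{\eta_A^2}{32}\right).
\]
\end{proposition}

\begin{proof}
Choose real orthonormal coordinates.  For a function $z$, let $\hat z$ be
obtained by replacing each coordinate $z^c$ by the pair $(z^c_+,z^c_-)$ of its
positive and negative parts.  Then
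\[
 \norm{\hat z}=\norm z,
 \qquad
 \norm{\hat z-\hat z'}\leqslant\norm{z-z'}.
\]
Since $y$ has mean zero, both $\sum_iy^c_+(i)$ and $\sum_iy^c_-(i)$ equal
$\frac12\sum_i\abs{y^c(i)}$, which is at most $\frac12\sqrt n\,\norm{y^c}$.
Hence $\frac12\leqslant\norm{Q\hat y}^2\leqslant1$.

Fix an edge $A$, write $s=s_A$ and $\eta=\eta_A$, and put
$\rho_A=\norm{Q_A\hat y}^2/\norm{Q\hat y}^2$.  We claim that
\begin{equation}\label{eq:rho}
 \rho_A\leqslant s\left(1+4(1-s)-\frac{\eta^2}2\right).
\end{equation}
By \eqref{eq:pairs}, $\norm{Q_A\hat y}^2\leqslant s$.  Thus
$\rho_A\leqslant2s$, which proves \eqref{eq:rho} when $s\leqslant\frac12$.

Now let $s>\frac12$ and $q=Q_Ay$.  The coordinates of $\hat q$ are nonnegative
and supported on $A$, so \eqref{eq:supported} gives
$\norm{\Pi_AQ\hat q}^2\geqslant\eta^2\norm{\hat q}^2=\eta^2s$.  Moreover,
$\norm{\hat y-\hat q}^2\leqslant1-s$.  Therefore
\[
 1-\rho_A=\frac{\norm{\Pi_AQ\hat y}^2}{\norm{Q\hat y}^2}
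 \geqslant\norm{\Pi_AQ\hat y}^2
 \geqslant\frac{\eta^2s}2-(1-s).
\]
As $2(1-s)\leqslant4s(1-s)$, this proves \eqref{eq:rho}.  Finally,
\eqref{eq:poincare} applied to $y$ and to $\hat y$ yields
\[
 \gamma\leqslant\sum_Aw_A\left(\frac{15}{16}s_A+\frac1{16}\rho_A\right),
\]
and we substitute \eqref{eq:rho}.
\end{proof}

For a given configuration, write
\begin{equation}\label{eq:R}
 R_A=(1-s_A)\left(1-\frac{s_A}4\right)+\frac{\eta_A^2s_A}{32}.
\end{equation}

\begin{corollary}\label{cor:criterion}
Let $v$ be an eigenvector of $H$, with eigenvalue $\theta$, in a representation
of $\Sn_n$.  Suppose that there are a linear functional $\ell$ and a
configuration such that $\ell(v)=1$ and
$\abs{\ell(\proj_Av)}\leqslant R_A$ for every edge $A$.  Then
$\theta\geqslant\gamma$.
\end{corollary}

\begin{proof}
Applying $\ell$ to $Hv=\theta v$ and taking real parts gives
$\theta\geqslant\sum_Aw_A(1-R_A)$.  This is the sum in
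Proposition~\ref{prop:folding}.
\end{proof}

\section{Harmonic forms}\label{sec:harmonic}

For a complex multilinear form $T$, let $\inj T$ be its \textbf{injective
norm}, the maximum of $\abs T$ on tuples of unit vectors.

Let $\lambda\vdash n$ have $d$ rows and depth $k\geqslant1$; note that
$d-1\leqslant k$.  Let $e_1,\ldots,e_d$ be the standard basis of $\C^d$, and let
$E_{cc'}$ be the matrix unit sending $e_{c'}$ to $e_c$.  Let $U^\lambda$ be the
space of $n$-linear forms $v$ on $\C^d$ such that
\begin{equation}\label{eq:highest-weight}
 \sum_{i=1}^nv(u_1,\ldots,E_{cc'}u_i,\ldots,u_n)
 =\begin{cases}
   \lambda_c\,v(u_1,\ldots,u_n),&c=c',\\
   0,&c>c'.
  \end{cases}
\end{equation}
The coefficient tensors of these forms are the highest weight vectors of weight
$\lambda$ in $(\C^d)^{\otimes n}$.  By Schur--Weyl
duality~\cite[Sections~6.1 and~15.5]{FultonHarris}, the action of $\Sn_n$ on
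the arguments makes $U^\lambda$ isomorphic to $S^\lambda$.  The case $c=c'=1$
shows that $v$ vanishes on a tuple of basis vectors unless exactly $k$ of them
differ from $e_1$.

We call $f\colon[n]^k\to\C$ \textbf{harmonic} if it vanishes on tuples with a
repeated entry and its sum over any one coordinate is zero.  We identify $f$
with the $k$-linear form
\[
 f(\phi_1,\ldots,\phi_k)
 =\sum_{i_1,\ldots,i_k}f(i_1,\ldots,i_k)\,\phi_1(i_1)\cdots\phi_k(i_k)
\]
on $\C^n$.  Its value is unchanged when any $\phi_b$ is replaced by $Q\phi_b$.

Let $v\in U^\lambda$ and $\mathbf c\in\set{2,\ldots,d}^k$.  For distinct
$i_1,\ldots,i_k$, let $f_{v,\mathbf c}(i_1,\ldots,i_k)$ be the value of $v$ on
the tuple with $e_{c_b}$ in position $i_b$ for each $b$, and $e_1$ elsewhere.
Extend $f_{v,\mathbf c}$ by zero.  It is harmonic: apply
\eqref{eq:highest-weight}, with $E_{c_b1}$, to such a tuple in which the entry
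$e_{c_b}$ has been reset to $e_1$.  The map $v\mapsto f_{v,\mathbf c}$ is
$\Sn_n$-equivariant, and if $v\neq0$ then $f_{v,\mathbf c}\neq0$ for some
$\mathbf c$.  In particular, $H$ has a harmonic eigenvector with eigenvalue
$\gamma_\lambda$.

The next lemma describes the effect of one edge.

\begin{lemma}\label{lem:block}
Let $f$ be harmonic, let $a=\abs A\geqslant k$, and let
$\phi_1,\ldots,\phi_k\in\C^n$.  Put $p_b=\Pi_AQ\phi_b$ and $q_b=Q_A\phi_b$.
Then
\begin{equation}\label{eq:block}
 \abs{(\proj_Af)(\phi_1,\ldots,\phi_k)}
 \leqslant\inj f\sum_{\substack{T\subseteq[k]\\\abs T\neq1}}
 \binom a{\abs T}^{-1}(a\eta_A)^{\abs T}
 \prod_{b\in T}\norm{q_b}\prod_{b\notin T}\norm{p_b}.
\end{equation}
In particular,
\begin{equation}\label{eq:block-crude}
 \abs{(\proj_Af)(\phi_1,\ldots,\phi_k)}
 \leqslant\inj f\prod_{b=1}^k\bigl(\norm{p_b}+k\eta_A\norm{q_b}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
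Since $\proj_Af$ is harmonic, we may replace $\phi_b$ by $p_b+q_b$.  Each $p_b$
is $\Sn_A$-invariant, and each $q_b$ is supported on $A$.  For
$T\subseteq[k]$, let $m_T$ be the mean of $\prod_{b\in T}q_b(\iota(b))$ over the
injections $\iota\colon T\to A$.  On tuples of distinct vertices, the
$\Sn_A$-average of $\bigotimes_{b\in T}q_b$ equals $m_T\ind_A^{\otimes T}$.  As
$f$ is supported on such tuples,
\begin{equation}\label{eq:expansion}
 (\proj_Af)(\phi_1,\ldots,\phi_k)
 =\sum_{T\subseteq[k]}m_T\,f(\phi_1^T,\ldots,\phi_k^T),
 \qquad
 \phi_b^T=\begin{cases}\ind_A,&b\in T,\\p_b,&b\notin T.\end{cases}
\end{equation}
For any map $\iota\colon T\to A$, the sum of $\sgn\tau$ over the
$\tau\in\Sn_T$ with $\iota\circ\tau=\iota$ is one if $\iota$ is injective, and
zero otherwise.  Hence
\[
 \sum_{\iota\text{ injective}}\ \prod_{b\in T}q_b(\iota(b))
 =\sum_{\tau\in\Sn_T}\sgn\tau
  \prod_{C\text{ a cycle of }\tau}\ \sum_{i\in A}\prod_{b\in C}q_b(i).
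\]
The factor belonging to $C$ is zero if $\abs C=1$.  Otherwise, by the
Cauchy--Schwarz inequality, its modulus is at most
$\prod_{b\in C}\norm{q_b}$.  Thus $m_T=0$ if $\abs T=1$, and in general
\[
 \abs{m_T}\leqslant\binom a{\abs T}^{-1}\prod_{b\in T}\norm{q_b}.
\]
Replacing $\ind_A$ by $Q\ind_A$ in \eqref{eq:expansion} gives
\eqref{eq:block}.  Inequality~\eqref{eq:block-crude} follows because
$\binom at\geqslant(a/k)^t$ for $t\leqslant k$.
\end{proof}

Let $f$ be a harmonic eigenvector with eigenvalue $\gamma_\lambda$.  Normalise
it, and choose unit vectors $\phi_b$, so that
\[
 f(\phi_1,\ldots,\phi_k)=\inj f=1.
\]
Since $1\leqslant\prod_b\norm{Q\phi_b}$, each $\phi_b$ has mean zero.  Hence
$y=k^{-1/2}(\phi_1,\ldots,\phi_k)$ is a configuration.  In the notation of
Lemma~\ref{lem:block}, it satisfies
\begin{equation}\label{eq:s-harmonic}
 s_A=\frac1k\sum_b\norm{q_b}^2,
 \qquad
 1-s_A=\frac1k\sum_b\norm{p_b}^2.
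\end{equation}
We use this choice in the next two proofs.

\begin{proof}[Proof of Theorem~\ref{thm:ranges}(i)]
Fix an edge $A$, and write $a=\abs A$, $s=s_A$, and $\eta=\eta_A$.  By
hypothesis, $\eta\leqslant10^{-2}k^{-3}$.  By \eqref{eq:s-harmonic} and the
inequality of the arithmetic and geometric means, the term $T=\varnothing$ in
\eqref{eq:block} is at most
\[
 (1-s)^{k/2}\leqslant(1-s)^{3/2}\leqslant(1-s)\left(1-\frac s2\right).
\]
Maclaurin's inequality and the bound $\binom kt/\binom at\leqslant(k/a)^t$ give
\[
 \sum_{\abs T=t}\binom at^{-1}(a\eta)^t\prod_{b\in T}\norm{q_b}
 \leqslant\bigl(k\eta\sqrt s\bigr)^t.
\]
As $\norm{p_b}\leqslant1$, the terms with $\abs T\geqslant3$ contribute at most
$2k^3\eta^3s$.  Since $k\geqslant3$, each term with $\abs T=2$ contains a
factor $\norm{p_b}\leqslant\sqrt{k(1-s)}$.  These terms therefore contribute at
most
\[
 k^{5/2}\eta^2s\sqrt{1-s}\leqslant\frac{s(1-s)}4+k^5\eta^4s.
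\]
Adding the three estimates, we obtain
\[
 \abs{(\proj_Af)(\phi_1,\ldots,\phi_k)}
 \leqslant(1-s)\left(1-\frac s4\right)
 +\eta^2s\bigl(k^5\eta^2+2k^3\eta\bigr)\leqslant R_A,
\]
because $10^{-4}+2\cdot10^{-2}<\frac1{32}$.  We conclude by
Corollary~\ref{cor:criterion}, with $\ell$ the evaluation at
$(\phi_1,\ldots,\phi_k)$.
\end{proof}

At depth two, the same expansion gives the following.

\begin{proposition}\label{prop:depth-two}
For every weighted hypergraph with $n\geqslant3$, we have
$\gamma_{(n-2,1,1)}\geqslant\gamma$.  If $n\geqslant4$ and every edge has at
least $r\geqslant2$ vertices, then
$\gamma_{(n-2,2)}\geqslant\frac{r-2}{r-1}\gamma$.
\end{proposition}

\begin{proof}
For $k=2$ and $a=\abs A$, identity~\eqref{eq:expansion} reads
\[
 (\proj_Af)(\phi_1,\phi_2)
 =f(p_1,p_2)-\frac{\sum_iq_1(i)q_2(i)}{a(a-1)}\,f(\ind_A,\ind_A).
\]
By \eqref{eq:s-harmonic}, the first term has modulus at most $1-s_A$.  Since
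$\abs{f(\ind_A,\ind_A)}\leqslant a$, the second has modulus at most
$s_A/(a-1)$.  The eigenvalue equation and \eqref{eq:poincare} now give
\[
 \gamma_\lambda\geqslant\sum_Aw_As_A\left(1-\frac1{\abs A-1}\right)
 \geqslant\frac{r-2}{r-1}\gamma.
\]
If $\lambda=(n-2,1,1)$, then $f=f_{v,\mathbf c}$ with $\mathbf c=(2,3)$ or
$(3,2)$.  Applying \eqref{eq:highest-weight}, with $E_{32}$, to a tuple of two
vectors $e_2$ and $n-2$ vectors $e_1$ shows that $f$ is antisymmetric.  The
second term then vanishes, and
$\gamma_\lambda\geqslant\sum_Aw_As_A\geqslant\gamma$.
\end{proof}

\section{The nearest product state}\label{sec:product}

When the depth is large, we maximise the $n$-linear form itself.  Let
$v\in U^\lambda$ be an eigenvector of $H$ with eigenvalue $\gamma_\lambda$.
Normalise it, and choose a tuple $u=(u_1,\ldots,u_n)$ of unit vectors, so that
\[
 v(u)=\inj v=1.
\]
Put $x(i)=u_iu_i^*$.  We give matrices the Hilbert--Schmidt norm.  The first
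lemma is a moment map computation of the kind used by Kempf and
Ness~\cite{KempfNess}.

\begin{lemma}\label{lem:moment}
We have $\sum_ix(i)=\diag(\lambda_1,\ldots,\lambda_d)$ and
$k\leqslant\norm{Qx}^2\leqslant2k$.
\end{lemma}

\begin{proof}
With all arguments but the $i$th fixed, $v$ is a linear functional of norm at
most one which takes the value one at $u_i$.  It is therefore
$\xi\mapsto u_i^*\xi$.  By \eqref{eq:highest-weight}, the sum
$\sum_iu_i^*E_{cc'}u_i$ equals $\lambda_c$ for $c=c'$ and zero for $c>c'$.
This sum is the $(c',c)$ entry of the Hermitian matrix $\sum_ix(i)$, which
proves the first assertion.  It follows that
$\norm{Qx}^2=n-n^{-1}\sum_c\lambda_c^2$.  The bounds follow from
$\lambda_1^2\leqslant\sum_c\lambda_c^2\leqslant n\lambda_1$.
\end{proof}

Throughout this section, $s_A$ and $R_A$ refer to the configuration
$y=Qx/\norm{Qx}$.  Thus
\begin{equation}\label{eq:s-product}
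 \norm{Q_Ax}^2\geqslant ks_A,
 \qquad
 \norm{\Pi_AQx}^2\leqslant2k(1-s_A).
\end{equation}

Carando and Rodr\'iguez~\cite{CarandoRodriguez} showed that a nonzero complex
symmetric form of degree at least three attains its norm only at collinear
vectors.  We need a quadratic estimate in this direction.

\begin{lemma}\label{lem:triple}
Let $T$ be a symmetric trilinear form on $\C^d$, where $d\geqslant2$.  For all
unit vectors $\xi_1,\xi_2,\xi_3$,
\[
 \abs{T(\xi_1,\xi_2,\xi_3)}
 \leqslant\left(1-\frac{\norm{\xi_1\xi_1^*-\xi_2\xi_2^*}^2}{100}\right)\inj T.
\]
\end{lemma}

\begin{proof}
We may assume that $\inj T=1$.  Let $h,h'$ be orthonormal, and put
$z=\zeta_1h+\zeta_2h'+\zeta_3\xi_3$, where the $\zeta_j$ are independent and
uniform on the unit circle.  Then $\E\norm z^2=3$ and
\[
 \E\norm z^4=9+2\abs{h^*\xi_3}^2+2\abs{h'^*\xi_3}^2\leqslant11.
\]
Consequently,
\begin{equation}\label{eq:orthogonal}
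 \abs{T(h,h',\xi_3)}
 =\frac16\Bigl\lvert\E\bigl[\overline{\zeta_1\zeta_2\zeta_3}\,T(z,z,z)\bigr]\Bigr\rvert
 \leqslant\frac{\E\norm z^3}6\leqslant\frac{\sqrt{33}}6<\frac{24}{25}.
\end{equation}
After changing the phase of $\xi_2$, we may write
$\xi_1=g\cos\vartheta+g'\sin\vartheta$ and
$\xi_2=g\cos\vartheta-g'\sin\vartheta$, with $g,g'$ orthonormal and
$0\leqslant\vartheta\leqslant\pi/4$.  Take $h=(g+g')/\sqrt2$ and
$h'=(g-g')/\sqrt2$.  By symmetry,
\[
 T(\xi_1,\xi_2,\xi_3)
 =\cos2\vartheta\;T(g,g,\xi_3)+2\sin^2\vartheta\;T(h,h',\xi_3).
\]
By \eqref{eq:orthogonal}, this has modulus at most
$1-\frac2{25}\sin^2\vartheta$.  It remains to note that
$\norm{\xi_1\xi_1^*-\xi_2\xi_2^*}^2=2\sin^22\vartheta\leqslant8\sin^2\vartheta$.
\end{proof}

\begin{corollary}\label{cor:contraction}
If $\abs A\geqslant3$, then $\abs{(\proj_Av)(u)}\leqslant\ee^{-ks_A/200}$.
\end{corollary}

\begin{proof}
Put $a=\abs A$ and $m=\lfloor a/3\rfloor$, so that $m\geqslant(a-1)/4$.  By
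\eqref{eq:pairs}, the mean of $\norm{x(i)-x(j)}^2$ over distinct $i,j\in A$ is
$2\norm{Q_Ax}^2/(a-1)$.  A random choice therefore shows that $A$ contains
disjoint triples $\set{i_t,j_t,l_t}$, for $1\leqslant t\leqslant m$, with
\[
 \sum_{t=1}^m\norm{x(i_t)-x(j_t)}^2\geqslant\frac{\norm{Q_Ax}^2}2
 \geqslant\frac{ks_A}2.
\]
The form $\proj_Av$ has injective norm at most one and is symmetric in each
triple.  Apply Lemma~\ref{lem:triple} to the triples in turn, each time
replacing the three arguments by unit vectors which maximise the modulus with
the other arguments fixed.  This gives
\[
 \abs{(\proj_Av)(u)}
 \leqslant\prod_{t=1}^m\left(1-\frac{\norm{x(i_t)-x(j_t)}^2}{100}\right)
 \leqslant\ee^{-ks_A/200}.\qedhere
\]
\end{proof}

This is smaller than $R_A$ unless both $1-s_A$ and $\eta_A$ are exponentially
small in $k$.  For such edges we return to harmonic forms.

\begin{lemma}\label{lem:full-edge}
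Let $k\geqslant12$, let $A\neq[n]$, and put
$\delta=(1-s_A+\eta_A^2)^{1/2}$.  If $\delta\leqslant1/(10k)$, then
\[
 \abs{(\proj_Av)(u)}\leqslant(14k^3\delta)^k.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:norm-comparison}
 \inj{f_{v,\mathbf c}}\leqslant(\ee k)^{k/2}
\end{equation}
for every $\mathbf c$.  Given unit vectors $\phi_1,\ldots,\phi_k\in\C^n$ and
numbers $\zeta_1,\ldots,\zeta_k$ of modulus one, put
\[
 z_i=e_1+k^{-1/2}\sum_{b=1}^k\zeta_b\phi_b(i)e_{c_b}.
\]
Then $\sum_i\norm{z_i-e_1}^2\leqslant k$, so
$\abs{v(z_1,\ldots,z_n)}\leqslant\prod_i\norm{z_i}\leqslant\ee^{k/2}$.  The
coefficient of $\zeta_1\cdots\zeta_k$ in $v(z_1,\ldots,z_n)$ is
$k^{-k/2}f_{v,\mathbf c}(\phi_1,\ldots,\phi_k)$, and Cauchy's estimate gives
\eqref{eq:norm-comparison}.

Put $a=\abs A$.  Since $\delta^2\geqslant\eta_A^2\geqslant1/(a(a+1))$, we have
$n\geqslant a+1\geqslant10k$.  Changing the phases of the $u_i$ affects neither
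$x$ nor the quantity to be estimated.  We may thus write
$u_i=\alpha_ie_1+\beta_i$, with $\alpha_i\geqslant0$ and
$\beta_i=\sum_{c\geqslant2}\beta_i^ce_c$.  Lemma~\ref{lem:moment} gives
$\sum_i\norm{\beta_i}^2=k$.  Hence
\[
 J=\bigl\{i:\norm{\beta_i}^2>\tfrac12\bigr\}
\]
has fewer than $2k$ elements.  The $(1,1)$ entry of $(Qx)(i)$ is
$k/n-\norm{\beta_i}^2$.  If $i\notin A$, then by \eqref{eq:s-product} its
modulus is at most $\sqrt{2k}\,\delta<\frac17$.  As $k/n\leqslant\frac1{10}$, it
follows that $J\subseteq A$.

For $c\geqslant2$, let $\psi^c(i)=\beta_i^c/\alpha_i$ for $i\notin J$, and let
$\psi^c$ vanish on $J$.  We claim that each function $\psi$ of the form
$\psi^c$, or $\ind_{\set j}$ with $j\in J$, satisfies
\begin{equation}\label{eq:factors}
 \norm\psi\leqslant\sqrt{2k},
 \qquad
 \norm{\Pi_AQ\psi}\leqslant2k\delta.
\end{equation}
For $\ind_{\set j}$, this follows from \eqref{eq:supported}.  For $\psi^c$, the
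first bound holds because $\alpha_i^2\geqslant\frac12$ outside $J$.  For the
second, let $\chi(i)=\alpha_i\beta_i^c$ be the $(c,1)$ entry of $x(i)$.  This
function has mean zero by Lemma~\ref{lem:moment}, so
$\norm{\Pi_A\chi}\leqslant\sqrt{2k}\,\delta$ by \eqref{eq:s-product}.  Put
$\omega=\psi^c-\chi$.  For $i\notin J$, we have
$\omega(i)=\beta_i^c\norm{\beta_i}^2/\alpha_i$ and
$\norm{\beta_i}\leqslant\alpha_i$, whence
\[
 \abs{\omega(i)}\leqslant\norm{\beta_i}^2,
 \qquad
 \abs{\omega(i)}\leqslant\abs{\chi(i)}.
\]
The first of these also holds on $J$, where
$\abs{\omega(i)}=\abs{\chi(i)}\leqslant\frac12$.  By \eqref{eq:supported}, we
obtain $\norm{\Pi_AQ(\omega\ind_A)}\leqslant k\eta_A$.  The second gives
$\norm{\omega\ind_{[n]\setminus A}}\leqslant\norm{\Pi_A\chi}$.  Therefore
\[
 \norm{\Pi_AQ\psi^c}\leqslant k\delta+2\sqrt{2k}\,\delta\leqslant2k\delta,
\]
which proves \eqref{eq:factors}.

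Now expand each $u_i$ in the standard basis.  Only tuples with exactly $k$
entries different from $e_1$ contribute to $(\proj_Av)(u)$.  Group them
according to the set $S=\set{j_1<\cdots<j_t}$ of positions in $J$ at which such
an entry occurs.  The contribution of $S$ is
\[
 \frac{\prod_{i\notin S}\alpha_i}{(k-t)!}
 \sum_{\mathbf c}\beta_{j_1}^{c_1}\cdots\beta_{j_t}^{c_t}\,
 (\proj_Af_{v,\mathbf c})
 \bigl(\ind_{\set{j_1}},\ldots,\ind_{\set{j_t}},
       \psi^{c_{t+1}},\ldots,\psi^{c_k}\bigr).
\]
There are at most $2^{\abs J}(d-1)^k\leqslant(4k)^k$ pairs $(S,\mathbf c)$, and
each coefficient has modulus at most one.  By \eqref{eq:block-crude},
\eqref{eq:norm-comparison}, and \eqref{eq:factors}, each value of
$\proj_Af_{v,\mathbf c}$ has modulus at most
\[
 (\ee k)^{k/2}\bigl(2k\delta+k\sqrt{2k}\,\delta\bigr)^k
 \leqslant\bigl(2\sqrt\ee\,k^2\delta\bigr)^k,
\]
where we used $k\geqslant12$.  Since $8\sqrt\ee<14$, the lemma follows.
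\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ranges}(ii)]
By Corollary~\ref{cor:criterion}, it suffices to show that
$\abs{(\proj_Av)(u)}\leqslant R_A$ for every edge $A$.  If $A=[n]$, then
$\proj_Av=0$, so assume that $A\neq[n]$.  Write $s=s_A$.

If $s\leqslant\frac12$, then Corollary~\ref{cor:contraction} gives
\[
 \abs{(\proj_Av)(u)}\leqslant\ee^{-2s}\leqslant1-\frac{5s}4\leqslant R_A.
\]
The middle inequality follows from convexity and $\ee^{-1}<\frac38$.

Suppose that $s>\frac12$, and define $\delta$ as in Lemma~\ref{lem:full-edge}.
By \eqref{eq:R}, we have $R_A\geqslant\delta^2/64$.  If
$\delta\geqslant8\ee^{-k/800}$, then Corollary~\ref{cor:contraction} gives
\[
 \abs{(\proj_Av)(u)}\leqslant\ee^{-k/400}\leqslant\frac{\delta^2}{64}.
\]
Otherwise,
\[
 (14k^3)^2\delta<1568\,k^6\ee^{-k/800}<1,
\]
since the middle expression is decreasing for $k\geqslant4800$ and is less than
$10^{-20}$ at $k=10^5$.  In particular, $\delta\leqslant1/(10k)$, and
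Lemma~\ref{lem:full-edge} yields
\[
 \abs{(\proj_Av)(u)}\leqslant\delta^{k/2}\leqslant\frac{\delta^2}{64}.\qedhere
\]
\end{proof}

\section{Two particles and the main theorems}\label{sec:two}

It remains to treat $(n-2,2)$.  We freeze one particle and apply
\eqref{eq:poincare} to the other; arguments of this type appear
in~\cite{Alon,KimSau}.  The value at the occupied vertex is supplied by
harmonic extension, as in the network reduction of~\cite{CLR}.  Its cost will
be paid one triple of vertices at a time.

For $\alpha,\beta\geqslant0$, write
$\alpha\mathbin{\Vert}\beta=\alpha\beta/(\alpha+\beta)$, with
$0\mathbin{\Vert}0=0$.

\begin{lemma}\label{lem:triangle}
Let $\kappa_{12},\kappa_{13},\kappa_{23}\geqslant0$, put
$\kappa_{ji}=\kappa_{ij}$, and let $g\in\R^3$.  Then
\[
 \sum(\kappa_{ij}\mathbin{\Vert}\kappa_{jl})(g_i-g_l)^2
 \leqslant\sum\kappa_{il}(g_i-g_l)^2,
\]
where both sums run over the three pairs $\set{i,l}$, and $j$ is the remaining
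index.
\end{lemma}

\begin{proof}
By continuity, we may assume that the weights are positive.  Let $L$ be the
Laplacian of the weighted triangle, and let $D$ be its diagonal part.  The
right-hand side is $g^{\mathsf T}Lg$.  The identity
\[
 (\kappa_{ij}\mathbin{\Vert}\kappa_{jl})(g_i-g_l)^2
 =\kappa_{ij}(g_i-g_j)^2+\kappa_{jl}(g_l-g_j)^2-\frac{(Lg)_j^2}{D_{jj}}
\]
shows that the left-hand side is
$2g^{\mathsf T}Lg-g^{\mathsf T}LD^{-1}Lg$.  The matrix $D^{-1/2}LD^{-1/2}$ is
singular, has trace three, and has spectrum in $[0,2]$.  Its nonzero
eigenvalues are therefore at least one.  Hence $LD^{-1}L-L$ is positive
semidefinite, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ranges}(iii)]
By Proposition~\ref{prop:depth-two}, we need only consider
$\lambda=(n-2,2)$.  The harmonic eigenvector $f_{v,(2,2)}$ is symmetric.  Taking
its real or imaginary part, we obtain a nonzero real symmetric matrix $M$, with
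zero diagonal and zero row sums, such that $HM=\gamma_\lambda M$.  Let $M_j$ be
its $j$th column.  For $j\in A$, let $m_j^A$ be the mean of $M_j$ on
$A\setminus\set j$, and put
\[
 \mathcal S=\sum_Aw_A\sum_{j\notin A}\norm{Q_AM_j}^2,
 \qquad
 \mathcal T=\sum_Aw_A\sum_{j\in A}\sum_{i\in A\setminus\set j}(M_{ij}-m_j^A)^2.
\]
The entries of $M$ with exactly one index in $A$ contribute
$2\sum_{j\notin A}\norm{Q_AM_j}^2$ to $\norm{M-\proj_AM}^2$.  On the pairs of
distinct vertices of $A$, the matrix $\proj_AM$ is constant.  Since the mean
minimises a sum of squared deviations,
\begin{equation}\label{eq:energy}
 \gamma_\lambda\norm M^2=\sum_Aw_A\norm{M-\proj_AM}^2
 \geqslant2\mathcal S+\mathcal T.
\end{equation}

Put $\theta_A=w_A(1-1/\abs A)$ and $\Theta_j=\sum_{A\ni j}\theta_A$.  Let $N_j$
be obtained from $M_j$ by replacing its $j$th entry with
\[
 t_j=\frac1{\Theta_j}\sum_{A\ni j}\theta_Am_j^A.
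\]
If $j$ lies in no edge, take $t_j=0$ and omit $j$ from the sums involving
$\Theta_j$ below.  As $M_j$ has mean zero and vanishes at $j$, we have
$\norm{QN_j}^2=\norm{M_j}^2+(1-1/n)t_j^2$.  For $j\in A$,
\[
 \norm{Q_AN_j}^2=\sum_{i\in A\setminus\set j}(M_{ij}-m_j^A)^2
 +\left(1-\frac1{\abs A}\right)(t_j-m_j^A)^2.
\]
Applying \eqref{eq:poincare} to every $N_j$ therefore gives
\begin{equation}\label{eq:columns}
 \gamma\norm M^2\leqslant\mathcal S+\mathcal T+\mathcal X,
\end{equation}
where
\[
 \mathcal X=\sum_j\sum_{A\ni j}\theta_A(t_j-m_j^A)^2
 =\sum_j\frac1{\Theta_j}\sum_{\set{A,B}}\theta_A\theta_B(m_j^A-m_j^B)^2.
\]
The last sum runs over unordered pairs of distinct edges containing $j$.  By
\eqref{eq:energy} and \eqref{eq:columns}, it is enough to prove that
$\mathcal X\leqslant\mathcal S$.

For such a pair, put $X=A\setminus B$ and $Z=B\setminus A$.  By
overlap-uniformity, either $A\cap B=\set j$ or $\abs A=\abs B$, so $X$ and $Z$
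are nonempty.  Let $\bar m^X$ and $\bar m^Z$ be the means of $M_j$ on these
sets.  In the first case, $m_j^A-m_j^B=\bar m^X-\bar m^Z$.  In the second, the
entries indexed by $A\cap B$ cancel, and
$m_j^A-m_j^B=\abs X(\bar m^X-\bar m^Z)/(\abs A-1)$.  In both cases,
\[
 (m_j^A-m_j^B)^2
 =\frac{\abs X\abs Z(\bar m^X-\bar m^Z)^2}{(\abs A-1)(\abs B-1)}.
\]
Jensen's inequality now gives
\begin{equation}\label{eq:overlap}
 \theta_A\theta_B(m_j^A-m_j^B)^2
 \leqslant\frac{w_A}{\abs A}\frac{w_B}{\abs B}
 \sum_{i\in X}\sum_{l\in Z}(M_{ij}-M_{lj})^2.
\end{equation}

For distinct vertices $i,j,l$, write
\[
 \kappa(ij\mid l)=\sum_{\substack{A\supseteq\set{i,j}\\A\not\ni l}}
 \frac{w_A}{\abs A}.
\]
The edges counted by $\kappa(ij\mid l)$ and $\kappa(jl\mid i)$ form disjoint
families, and all of them contain $j$.  Hence
$\Theta_j\geqslant\kappa(ij\mid l)+\kappa(jl\mid i)$.  Summing
\eqref{eq:overlap}, we obtain
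\[
 \mathcal X\leqslant\sum_j\sum_{\set{i,l}\not\ni j}
 \bigl(\kappa(ij\mid l)\mathbin{\Vert}\kappa(jl\mid i)\bigr)(M_{ij}-M_{lj})^2.
\]
On the other hand, \eqref{eq:pairs} gives
\[
 \mathcal S=\sum_j\sum_{\set{i,l}\not\ni j}\kappa(il\mid j)(M_{ij}-M_{lj})^2.
\]
Group the terms of both sums according to the triple $\set{i,j,l}$.  On this
triple, apply Lemma~\ref{lem:triangle} with $g_i=M_{jl}$, $g_j=M_{il}$,
$g_l=M_{ij}$, and with $\kappa_{il}=\kappa(il\mid j)$ and its permutations.
This proves that $\mathcal X\leqslant\mathcal S$.
\end{proof}

We can now assemble the three ranges.

\begin{proof}[Proof of Theorems~\ref{thm:uniform} and~\ref{thm:two-particle-reduction}]
Take $r_0=10^{34}$, and suppose that every edge has at least $r\geqslant r_0$
vertices.  Let $\lambda$ have depth $k$.  If $3\leqslant k<10^5$, then
$10^4k^6<r_0$ and Theorem~\ref{thm:ranges}(i) applies.  If $k\geqslant10^5$,
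then Theorem~\ref{thm:ranges}(ii) applies.  Thus
$\gamma_\lambda\geqslant\gamma$ whenever $k\geqslant3$.  Together with
Proposition~\ref{prop:depth-two}, this gives
\[
 \gap(w)=\min\bigl\{\gamma,\gamma_{(n-2,2)}\bigr\}
 \geqslant\frac{r-2}{r-1}\gamma.
\]
The permutation module on two-element subsets of $[n]$ is
$S^{(n)}\oplus S^{(n-1,1)}\oplus S^{(n-2,2)}$, so the minimum is the gap of the
two-particle exclusion process.  This proves
Theorem~\ref{thm:two-particle-reduction}.  If the hypergraph is
overlap-uniform, then Theorem~\ref{thm:ranges}(iii) shows that the minimum is
$\gamma$, which proves Theorem~\ref{thm:uniform}.
\end{proof}

\begin{remark}
Let $G$ be a finite group, and replace $\proj_A$ by the average over the
subgroup $G\wr\Sn_A$ of $G\wr\Sn_n$.  Levhari and
Puder~\cite[Section~1.3]{LevhariPuder} proved that, for every weighted
hypergraph, the resulting walk on $G\wr\Sn_n$ has spectral gap $\gap(w)$.
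Theorems~\ref{thm:uniform} and~\ref{thm:two-particle-reduction} therefore hold
for all these groups, with the same $r_0$.
\end{remark}

\begin{remark}
Our arguments leave three parts of Caputo's conjecture undecided.  The first
is the representation $(n-2,2)$ when edges of different sizes share two or more
vertices; the cancellation behind \eqref{eq:overlap} then fails.  By
Theorem~\ref{thm:two-particle-reduction}, this is the only obstacle when all
edges are large.  The second is the range $3\leqslant k<10^5$ in the presence
of an edge with fewer than $10^4k^6$ vertices.  The third is large depth for
hypergraphs which have both edges of size two and larger edges.
Lemma~\ref{lem:triple} has no bilinear analogue, since a symmetric bilinear
form can attain its norm at a pair of orthogonal vectors.  Edges of size two
are exactly those covered by the Octopus inequality, and a full proof may well
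require a way of combining that inequality with the maximum principle.
\end{remark}

\end{document}
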